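# The generating function of two Ising models on planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count planar maps, by edges and vertices, with a weight equal to the square of their Ising partition function. More generally, we solve the isotropic Ashkin–Teller model on planar maps. The generating function is obtained by inverting a pair of explicit Lambert series.

For two Ising copies on maps counted by edges, we prove that a phase transition occurs at $\nu_c=\cot((\kappa-\pi)/4)$, where $\kappa$ is the first positive root of $\tan\kappa=\kappa$. At this point the generating function has a logarithmic singularity. The radius of convergence has a non-analytic term of order $|\nu-\nu_c|^3\log|\nu-\nu_c|$.

The proof adapts the height function approach that Bousquet-Mélou and Elvey Price developed for Eulerian orientations.

## 1. Introduction

Planar maps are connected graphs drawn on the sphere without crossings. Physicists use them as discrete random surfaces, often equipped with a model of statistical mechanics. The prototype is the Ising model, whose partition function on a map $M$ is
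$$Z_M(\nu)=\sum_{\sigma}\nu^{\#\{\text{edges whose two ends have the same spin}\}},$$
where $\sigma$ assigns a spin $\pm1$ to each vertex. The model was solved on random lattices by Kazakov and Boulatov [8, 17]. The series $\sum_M t^{\mathrm e(M)}Z_M(\nu)$, where $\mathrm e(M)$ is the number of edges, is algebraic [5].

Replacing $Z_M$ by $Z_M^2$ amounts to putting two independent Ising configurations on the same map. Models with several copies were studied in the early nineties, because two copies reach the borderline central charge $1$ of two-dimensional quantum gravity. These studies relied on simulations, series expansions and limits with many copies [3, 11, 12, 16]. To our knowledge, the case of two copies has remained unsolved.

We solve it as a special case of the *Ashkin–Teller model* [2]. Here each vertex carries two spins, and an edge has weight $w_j$ if exactly $j$ of the two spins differ between its ends. Let $Z^{\rm AT}_M$ be the partition function. The choice $(w_0,w_1,w_2)=(\nu^2,\nu,1)$ gives $Z_M(\nu)^2$.

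Two subfamilies of this model were solved earlier on planar maps. One is the four-state Potts model $w_1=w_2$ [6, 7]. The other is the self-dual case with weight $1/2$ per vertex, which is the six-vertex model [13, 19, 22]. For $\nu>1$, the only two-copy model they contain is $\nu=1+\sqrt2$ with vertex weight $1/2$.

Our strategy comes from the enumeration of Eulerian orientations by Bousquet-Mélou and Elvey Price [9, 10]. They encode the decoration as a height function, cut the map along a level set, and check an explicit solution of the resulting equations. We do the same for heights whose weights depend on their parity.

Assume that $|w_2|<w_1<w_0$. Then
$$a=\frac{w_0-w_2}2,\qquad b=w_1,\qquad c=\frac{w_0+w_2}2$$
are the sides of a triangle. Let $\theta$ be the angle between $a$ and $c$, and $\varphi$ the angle between $b$ and $c$. Put
$$\delta=a\sin\theta=b\sin\varphi,\qquad p=a+b+c.$$
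For indeterminates $r,s$ and $n\ge1$, let $X_n=e^{i\theta}r^n$, $Y_n=e^{i\varphi}s^n$, and
$$U_n=\frac{X_n(1-Y_n)}{1-X_nY_n},\qquad V_n=\frac{Y_n(1-X_n)}{1-X_nY_n}.$$
Taking real and imaginary parts coefficientwise, define
$$S_j=\frac1\delta\sum_{n\ge1}n^j\operatorname{Im}(U_n+V_n),\qquad N=\sum_{n\ge1}\operatorname{Re}(V_n-U_n),$$
$$A=\frac1{1+pS_0},\qquad B=\frac{1-A}{p},\qquad T=\frac A2+(1-A)\frac{a+c-b}{2c}+AN .$$

**Theorem 1.1.** *Let $r,s$ be the unique power series in $u,v$, with no constant term, such that*
$$u=r\,\frac{\partial B}{\partial r},\qquad v=s\,\frac{\partial B}{\partial s}.\tag{1}$$
*Then the generating function of rooted planar maps, with $\mathrm v(M)$ the number of vertices, is*
$$\sum_M t^{\mathrm e(M)}w^{\mathrm v(M)}Z_M^{\rm AT}=\frac2{t^2}\,Q(2wt,t),$$
*where $Q(u,v)$ is given by*
$$p\,Q=v+(u-v)T-\tfrac12A^3S_2.\tag{2}$$
*Moreover $(\partial_u+\partial_v)Q=B(r,s)$.*

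The expansion of $Q$ starts with
$$Q=uv+(b+c)u^2v+(a+c)uv^2+\cdots .$$

Our second result locates a phase transition. Let
$$g=\frac{\theta+\varphi}{2\pi}\in\Big(0,\frac12\Big),\qquad \chi=\frac{\pi\theta}{\theta+\varphi},$$
$$u_c=\delta\,\frac{1+(\pi-\chi)\cot\chi}{(\theta+\varphi)p^2},\qquad v_c=\delta\,\frac{1-\chi\cot\chi}{(\theta+\varphi)p^2},\qquad \lambda_c=\frac{u_c}{v_c}.$$

**Theorem 1.2.** *Let $\rho(\lambda)$ be the radius of convergence of $Q(\lambda t,t)$, and write $\varepsilon=1-t/\rho(\lambda)$. Below, $q_0,q_1,q_2$ depend on $\lambda$, and $\varepsilon\downarrow0$.*

1. *We have $\rho(\lambda_c)=v_c$, and*
$$Q(\lambda_ct,t)=q_0-q_1\varepsilon+\big(K+o(1)\big)\frac{\varepsilon}{\log(1/\varepsilon)},\qquad K=\frac{(1-g)\delta^2}{g^2p^4}.$$
2. *For $\lambda\ne\lambda_c$ close to $\lambda_c$, we have $Q(\lambda t,t)=q_0-q_1\varepsilon+q_2\varepsilon^{3/2}+O(\varepsilon^2)$ with $q_2>0$.*
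3. *There are a function $\rho_0$, analytic at $\lambda_c$, and a constant $K'>0$ such that, as $\lambda\to\lambda_c$,*
$$\rho(\lambda)=\rho_0(\lambda)+\big(K'+o(1)\big)\,|\lambda-\lambda_c|^{\frac{2-2g}{1-2g}}\log\frac1{|\lambda-\lambda_c|}.$$

For two Ising copies the triangle has a right angle, so $g=1/4$.

**Theorem 1.3.** *Let $F(t,\nu)=\sum_Mt^{\mathrm e(M)}Z_M(\nu)^2$, with radius of convergence $\varrho(\nu)$. Let $\kappa=4.4934\ldots$ be the least positive root of $\tan\kappa=\kappa$, and let*
$$\nu_c=\cot\frac{\kappa-\pi}4=2.8454\ldots$$
*Then*
$$\varrho(\nu_c)=\frac{2(\nu_c-1)}{\kappa\,\nu_c(\nu_c+1)(\nu_c^2+1)}\approx\frac1{121.18}.$$
*With $\varepsilon=1-t/\varrho(\nu)$, the leading singular term of $F$ is $6\kappa^2\varepsilon/\log(1/\varepsilon)$ at $\nu=\nu_c$. It is a positive multiple of $\varepsilon^{3/2}$ for $\nu\neq\nu_c$ close to $\nu_c$. Finally, $\varrho(\nu)$ is the sum of a function analytic at $\nu_c$ and of a term equivalent to a positive multiple of $|\nu-\nu_c|^3\log(1/|\nu-\nu_c|)$.*

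The first coefficients are
$$F=4+(8\nu^2+8\nu+4)\,t+(36\nu^4+64\nu^3+72\nu^2+32\nu+12)\,t^2+\cdots .$$

**Remarks**

**1.** The coefficients of $S_j$ and $N$ are rational in $a,b,c$, with monomial denominators. Those of $Q$ are polynomials. So Theorem 1.1 extends to all weights with $abc\ne0$.

**2.** For $a=b=c=1$ we get $\lambda_c=1$, $v_c=\sqrt3/(12\pi)$ and $K=1/18$. These are the values found in [9] for quartic Eulerian orientations.

**3.** Applied naively to two independent copies, the KPZ relation [18] predicts the exponent $2+\sqrt2$ in the last statement of Theorem 1.3. The true exponent is $3$.

**Outline of the paper.** Section 2 turns spins into heights. Section 3 gives functional equations, which are solved in Section 4. Theorems 1.2 and 1.3 are proved in Section 5, and Section 6 lists what remains open.

## 2. Definitions

### 2.1. Maps and labelled quadrangulations

All maps are planar and rooted at a corner. Loops and multiple edges are allowed, and so is the *atomic* map, with one vertex and no edge.

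A *labelled quadrangulation* is a map with all faces of degree $4$ and with integer labels on its vertices. Adjacent labels differ by $\pm1$, and the root edge goes from $0$ to $1$. We assign the following weights.

- A vertex has weight $u$ if its label is even, and $v$ otherwise.
- A face with labels $\ell-1,\ell,\ell+1,\ell$ has weight $a$ if $\ell$ is even, and $b$ otherwise.
- A face with only two distinct labels has weight $c$.

From now on, $Q(u,v)$ denotes $uv$ plus the generating function of labelled quadrangulations.

### 2.2. From spins to labels

The following correspondence is classical on a fixed graph [14, 15, 21].

**Lemma 2.1.** *We have $\sum_Mt^{\mathrm e(M)}w^{\mathrm v(M)}Z^{\rm AT}_M=2t^{-2}Q(2wt,t)$.*

*Proof.* The atomic map contributes $4w$ to both sides. Let $M$ be another map, with spins $\sigma,\sigma'$, and put $\tau=\sigma\sigma'$. An edge $xy$ has weight $b$ if $\tau_x\ne\tau_y$, and $c+a\sigma_x\sigma_y$ otherwise.

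Expand the product over edges and sum over $\sigma$. This gives a factor $2^{\mathrm v(M)}$ and forces the edges where $a$ was chosen to form an even subgraph. Such a subgraph is the set of interfaces of exactly two spin configurations $\tau^*$ on the faces. Hence
$$Z_M^{\rm AT}=2^{\mathrm v(M)-1}\sum_{\tau,\tau^*}\ \prod_{\text{edges}}\text{weight}.$$
Here an edge has weight $b$ if $\tau$ changes along it, $a$ if $\tau^*$ changes across it, $c$ if neither changes, and $0$ if both do. Fixing the spins of the root vertex and root face gives a factor $4$.

Now put a new vertex in each face of $M$, join it to all corners of this face, and erase the edges of $M$. This is the usual bijection between maps and quadrangulations.

Read $\tau$ as a label $0$ or $2$ modulo $4$, and $\tau^*$ as a label $1$ or $3$, with $0$ and $1$ at the root. The resulting increments $\pm1$ sum to zero around each quadrangle, because two opposite vertices have equal labels. So the labels lift uniquely to those of a labelled quadrangulation, with the right face weights. Reduction modulo $4$ is the inverse operation. Euler's relation gives the power of $t$. ∎

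## 3. Functional equations

Let $\alpha_\pm=\sqrt a\,e^{\pm i\theta/2}$ and $\beta_\pm=\sqrt b\,e^{\pm i\varphi/2}$. Then
$$\alpha_+\alpha_-=a,\qquad\beta_+\beta_-=b,\qquad\alpha_+^2+\beta_-^2=\alpha_-^2+\beta_+^2=c.\tag{3}$$

A *triangle* is a face of degree $3$ with labels $\ell,\ell,\ell\pm1$. Its *base* is the side with two labels $\ell$. Its weight is $\alpha_\pm$ if $\ell$ is even, and $\beta_\pm$ otherwise.

Split each face of a labelled quadrangulation by a diagonal joining two equal labels. There is one way to do so if the face has three distinct labels, and two ways otherwise. By (3), summing over these choices restores the face weights. This use of complex weights goes back to [4], and to [19, 22] for maps.

An *even patch of degree $k$* is a map with integer labels in which the root face has degree $k$, all vertices of the root face have label $0$, and all other faces are triangles. *Odd patches* are defined likewise, with label $1$ on the root face. Let $E_k$ and $O_k$ be their generating functions, so that $E_0=u$ and $O_0=v$. A patch with $n$ vertices has $2n-k-2$ triangles. Hence $E_k$ and $O_k$ are power series in $u,v$ of valuation at least $1+k/2$.

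**Proposition 3.1.** *For $k\geq 0$,*
$$E_{k+1}=\sum_{i+j=k-1}E_iE_j+\sum_\pm\sum_{i,j\ge0}\binom{i+j}{i}\alpha_\pm^{i+1}\beta_\mp^{j}\,E_{k+i}\,O_j,\tag{4}$$
*and the same equation holds after exchanging $(E,\alpha)$ and $(O,\beta)$. Moreover*
$$pQ=\alpha_+E_1+\beta_-O_1.\tag{5}$$

*Proof.* Take an even patch of degree $k+1$. If its root edge is a bridge, deleting it gives the first sum.

Otherwise the root edge is the base of a triangle with labels $0,0,\pm1$. Each triangle has exactly two sides with distinct end labels. Crossing these sides, we follow a closed ring of triangles, that is, a level line. After the first triangle, the ring has $i$ triangles based at level $0$ and $j$ based at level $\pm1$. They can come in any of $\binom{i+j}{i}$ orders, and the ring has weight $\alpha_\pm^{i+1}\beta_\mp^j$.

Erasing the crossed edges leaves two connected maps, as in the ring decomposition of [7]. One is an odd patch of degree $j$, up to a shift of labels by $2$. The other has a new face of degree $i+1$ next to the root edge. Deleting that edge gives an even patch of degree $k+i$. The first triangle determines how both patches are rooted, and the construction is reversible. This proves (4), and the odd case is symmetric.

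Cutting a split labelled quadrangulation along the ring through its root edge gives in the same way
$$Q=\sum_{i,j\geq 0}\binom{i+j}i\alpha_+^i\beta_-^jE_iO_j,$$
where the term $i=j=0$ is $uv$. Negating all labels preserves the weights of quadrangulations, so $Q$ also equals the same sum with $\alpha_-,\beta_+$.

The case $k=0$ of the equations now reads $E_1=(\alpha_++\alpha_-)Q$ and $O_1=(\beta_++\beta_-)Q$. Together with (3), this gives (5). ∎

Writing $E(x)=\sum E_kx^k$ and $O(x)=\sum O_kx^k$, equation (4) becomes
$$E(x)=u+x^2E(x)^2+x\,[x^{\ge0}]\sum_\pm\frac{\alpha_\pm E(x)}{1-\alpha_\pm/x}\;O\!\left(\frac{\beta_\mp}{1-\alpha_\pm/x}\right).$$
As in [9], it combines a non-negative part with a Möbius substitution.

## 4. Solution

### 4.1. A conformal map

The series $S_j$ and $N$ converge for $|r|,|s|<1$. Let $\mathcal U$ be the set of $(r,s)\in(0,1)^2$ with $1+pS_0\neq0$, and define $u,v$ on $\mathcal U$ by (1).

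Let $\mathcal A$ be the annulus $\sqrt r\le|\zeta|\le1/\sqrt s$. Its inner and outer circles $C_1$ and $C_2$ are oriented counterclockwise. We use the following fact three times.

> **(R)** A function holomorphic near $\mathcal A$ that maps each of $C_1$ and $C_2$ into a straight line is constant.

Indeed, its Laurent coefficients satisfy $|c_{-n}|=r^n|c_n|$ and $|c_n|=s^n|c_{-n}|$ for $n\ge1$.

Let $o$ be the point such that $o\in e^{i\theta/2}\mathbb R$ and $1-o\in e^{-i\varphi/2}\mathbb R$. It is the incentre of our triangle placed on the base $[0,1]$, so that
$$o=\frac{a+c-b}{2c}+\frac{i\delta}{p}.$$
Define
$$f(\zeta)=\frac{A\zeta}{\zeta-1}+(1-A)\,o+A\sum_{n\ge1}\big(\overline{V_n}\,\zeta^n-U_n\zeta^{-n}\big),$$
$$\hat f(\zeta)=\overline{f(\bar\zeta)},\qquad H=\frac{f-\hat f}{2i\delta}.$$

**Lemma 4.1.** *Let $(r,s)\in\mathcal U$.*

1. *We have $f\in e^{i\theta/2}\mathbb R$ on $C_1$, and $1-f\in e^{-i\varphi/2}\mathbb R$ on $C_2$.*
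2. *The function $H$ is holomorphic near $\mathcal A$, and $H(1)=0$.*
3. *The integral $\frac1{2\pi i}\oint H\,df=\frac1{4\pi\delta}\oint\hat f\,df$ equals $u$ on $C_1$, and $v$ on $C_2$.*
4. *The map $f$ is conformal from the interior of $\mathcal A$ onto the Riemann sphere minus the two segments $f(C_1)$ and $f(C_2)$.*

*Proof.* On $C_1$, the coefficients of $\zeta^n$ and $\zeta^{-n}$ in $f$ are $-A(1-\overline{V_n})$ and $-AU_n$. On $C_2$, those in $1-f$ are $-A\overline{V_n}$ and $-A(1-U_n)$. So the first claim follows from $U_n=X_n(1-V_n)$ and $V_n=Y_n(1-U_n)$.

The poles of $f$ and $\hat f$ at $1$ cancel in $H$, and $H(1)=(1-A)/p-AS_0=0$.

The Laurent expansion on $C_1$ gives the value $\frac{A^2}\delta\sum_n n\operatorname{Im}\big(U_n(1-V_n)\big)$ for the first integral. Since $r\partial_r(U_n+V_n)=nU_n(1-V_n)$, this is $A^2r\partial_rS_0=u$. The circle $C_2$ is treated in the same way.

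Finally, $f$ has a single simple pole, and $f(C_1)$, $f(C_2)$ do not wind around any point outside the segments. By the argument principle, each such value is taken exactly once. As $f$ is open, the last claim follows. ∎

### 4.2. Checking the equations

**Proposition 4.2.** *For small $r,s>0$, the function $\mathsf H=H\circ f^{-1}$ is given, away from $0$ and $1$, by*
$$\mathsf H(z)=\sum_{k\ge0}\frac{\alpha_+^kE_k}{z^{k+1}}+\sum_{k\ge0}\frac{\beta_-^kO_k}{(1-z)^{k+1}}.\tag{6}$$

*Proof.* The two segments are close to $0$ and to $1$ respectively. The function $\mathsf H$ is bounded and holomorphic outside them, and vanishes at infinity. By Cauchy's formula, (6) holds with the coefficients
$$\tilde E_k=\frac1{2\pi i}\oint_{C_1}\Big(\frac f{\alpha_+}\Big)^kH\,df,\qquad\tilde O_k=\frac1{2\pi i}\oint_{C_2}\Big(\frac{1-f}{\beta_-}\Big)^kH\,df .$$
In these integrals $H$ may be replaced by $-\hat f/(2i\delta)$. Lemma 4.1 then shows that they are real, and that $\tilde E_0=u$ and $\tilde O_0=v$.

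On $C_1$, write $f=\alpha_+\mu$ with $\mu$ real. As $\alpha_+\hat f$ is real and $\operatorname{Im}\alpha_+^2=\delta$, we have $\operatorname{Re}(\alpha_+H)=\mu/2$. Put
$$\mathcal E(\mu)=\sum_k\tilde E_k\mu^{-k-1},\qquad h_\pm(\mu)=\sum_j\frac{\alpha_\pm\beta_\mp^j\tilde O_j}{(1-\alpha_\pm\mu)^{j+1}}.$$
Then $\alpha_+\mathsf H(\alpha_+\mu)=\mathcal E+h_+$. Thus $\mathcal E$ extends to a bounded holomorphic function outside a small real segment. Since all coefficients are real, on this segment we have
$$\mathcal E(\mu+i0)+\mathcal E(\mu-i0)=\mu-h_+(\mu)-h_-(\mu).$$

It follows that $\mathcal E^2-(\mu-h_+-h_-)\mathcal E$ has no jump across the segment, and is therefore holomorphic in a disc around it. Its coefficient of $\mu^{-k-1}$ vanishes, which is equation (4) for $\tilde E$ and $\tilde O$.

On $C_2$, write $1-f=\beta_-\mu$. Then $\operatorname{Re}(\beta_-H)=\mu/2$, and the same argument gives the odd equation.

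It remains to identify the coefficients. Move the contours to $|\zeta|=1/20$ and $|\zeta|=20$, and read complex conjugation as the substitution $(\theta,\varphi)\mapsto(-\theta,-\varphi)$. The integrands are then holomorphic in $(r,s)$ near $(0,0)$, where $f\to\zeta/(\zeta-1)$ and $H\to0$.

Moreover $(u,v)=(r/a,s/b)+\cdots$. So $\tilde E_k$ and $\tilde O_k$ are holomorphic functions of $(u,v)$ in a fixed polydisc, and vanish at the origin. In this polydisc, $|\alpha_+^k\tilde E_k|$ and $|\beta_-^k\tilde O_k|$ are $O(10^{-k})$.

The sums in (4) therefore converge uniformly, and we may extract Taylor coefficients. The terms of total degree $m$ on the right only involve terms of degree less than $m$ of the unknowns. By induction on $m$, we get $\tilde E_k=E_k$ and $\tilde O_k=O_k$. ∎

By (5) and (6), as $z\to\infty$,
$$\mathsf H(z)=\frac{u-v}z+\frac{pQ-v}{z^2}+O(z^{-3}).\tag{7}$$
On the other hand, with $\omega=\log\zeta\to0$, the definition of $f$ gives
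$$f=\frac A\omega+T+O(\omega),\qquad H=\frac{u-v}A\,\omega-\frac{AS_2}2\,\omega^2+O(\omega^3).$$
Hence $\omega=A/z+AT/z^2+O(z^{-3})$. Comparing with (7) proves (2).

### 4.3. Derivatives

Let $\partial$ be a real linear combination of $\partial_r$ and $\partial_s$, acting at fixed $\zeta$. We consider the form
$$\Omega=\partial H\,df-\partial f\,dH=\frac{\partial f\,d\hat f-\partial\hat f\,df}{2i\delta},$$
a standard tool for varying spectral curves [20].

**Lemma 4.3.** *On $\mathcal U$ we have $\Omega=\big(\varpi\,\partial u+(1-\varpi)\,\partial v\big)\,d\zeta/\zeta$, where*
$$\varpi=\frac1{1-\zeta}+\sum_{n\ge1}\frac{r^n(1-s^n)\zeta^{-n}-s^n(1-r^n)\zeta^n}{1-r^ns^n}.$$

*Proof.* Since $H(1)=0$ identically, the only singularity of $\Omega$ is a pole at $1$ of order at most one. Integration by parts shows that its integrals over $C_1$ and $C_2$ are $2\pi i\,\partial u$ and $2\pi i\,\partial v$.

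The form $\Omega$ is unchanged if $\partial$ is replaced by $\partial+\frac{\partial r}{2r}\zeta\partial_\zeta$, the derivative that follows the moving circle $C_1$. By Lemma 4.1(1), $\Omega$ is thus purely imaginary along $C_1$. The same holds along $C_2$.

The function $\varpi$ is real on both circles, with mean $1$ on $C_1$ and $0$ on $C_2$. So the two sides of the identity have the same periods, and hence the same residue. Their difference, divided by $d\zeta/\zeta$, is constant by (R). It has mean zero, so it vanishes. ∎

Near $\zeta=1$ we have $\Omega=(\partial\mathsf H)(z)\,dz$, where $\partial$ now acts at fixed $z$. Also
$$\varpi=-\frac1\omega+\frac12+N'+O(\omega),\qquad N'=\sum_{n\ge1}\frac{r^n-s^n}{1-r^ns^n}.$$
Extracting the coefficient of $z^{-2}$ and using (7) gives
$$p\,(\partial_u+\partial_v)Q=1-A,\qquad p\,\partial_uQ=(1-A)\operatorname{Re}o+A(N-N').\tag{8}$$
With Lemma 2.1, this completes the proof of Theorem 1.1. ∎

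## 5. Singular behaviour

Call a point of $\mathcal U$ *regular* if $u>0$, $v>0$, and the Jacobian of $(r,s)\mapsto(u,v)$ is non-zero. Let $\mathcal G$ be the connected component of the set of regular points that contains all small positive $(r,s)$.

**Lemma 5.1.** *For $(r,s)\in\mathcal G$, the series $Q$ converges in a neighbourhood of $(u,v)$, and (2) and (8) hold.*

*Proof.* Let $\mathcal D$ be the interior of the set of points of $(0,\infty)^2$ where $Q$ converges. The coefficients of $Q$ are non-negative, so $\mathcal D$ is stable under decreasing the coordinates.

Consider the points of $\mathcal G$ whose image lies in $\mathcal D$ and near which (2) holds. They form a non-empty open set. Take a limit point of this set in $\mathcal G$, with image $(u_*,v_*)$.

By local inversion, (2) defines an analytic function on a small square centred at $(u_*,v_*)$. The intersection of this square with $\mathcal D$ is connected, so the function equals $Q$ there. Hence the series $Q(tu_*,tv_*)$ converges for $t<1$ and extends analytically at $t=1$. By Pringsheim's theorem, it converges for some $t>1$.

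Our set is thus closed in $\mathcal G$, and equals $\mathcal G$. The identities (8) follow by analyticity. ∎

### 5.1. A second expression

We use new coordinates $\xi\in(0,\pi)$, $L>0$ and $W$, defined by
$$r=e^{-4\pi\xi/L},\qquad s=e^{-4\pi(\pi-\xi)/L},\qquad\zeta=e^{2\pi W/L}.$$
The circles $C_1$ and $C_2$ become the lines $\operatorname{Re}W=-\xi$ and $\operatorname{Re}W=\pi-\xi$. Put $\eta=g(\xi-\chi)$ and
$$q(W)=\frac{e^{i(1/2-g)W}}{2\sin(W/2)},\qquad G(W)=q(W)-e^{i\theta}q(W+2\xi).$$

**Lemma 5.2.** *We have*
$$f=o+\frac{AL}{2\pi}\sum_{n\in\mathbb Z}G(W+inL),\qquad \frac1A=\frac{pL\,\Gamma}{2\pi\delta},$$
*where*
$$\Gamma=g-\frac12+\frac{\sin(\xi-2\eta)}{2\sin\xi}+2\sum_{j\ge1}\frac{\sin^2(j\xi-\eta)}{e^{(j-g)L}-1}-2\sum_{j\ge0}\frac{\sin^2(j\xi+\eta)}{e^{(j+g)L}-1}.\tag{9}$$

*Proof.* We have $q(-\overline W)=-\overline{q(W)}$ and $q(W+2\pi)=e^{-2\pi ig}q(W)$. So $G$ takes values in $e^{i\theta/2}\mathbb R$ on the first line, and in $e^{-i\varphi/2}\mathbb R$ on the second. Its only pole in the strip is at $0$, with residue $1$. It decays exponentially, because
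$$q(W)=-i\sum_{j\ge1}e^{i(j-g)W}\quad(\operatorname{Im}W>0),\qquad q(W)=i\sum_{j\ge0}e^{-i(j+g)W}\quad(\operatorname{Im}W<0).$$
By (R), the two sides of the first identity differ by a constant. This constant lies in $e^{i\theta/2}\mathbb R\cap e^{-i\varphi/2}\mathbb R=\{0\}$.

By the above expansions, the constant term of $\sum_nG(W+inL)$ at $W=0$ has imaginary part $-\Gamma$. The constant term of $f$ is real, and $\operatorname{Im}o=\delta/p$. This gives the second identity, which extends to all $(r,s)\in(0,1)^2$ by analyticity. ∎

With $\Psi=1/\Gamma$ and $C=\delta/(2\pi p^2)$, equations (1) become
$$u=C\big(\Psi-L\Psi_L+(\pi-\xi)\Psi_\xi\big),\qquad v=C\big(\Psi-L\Psi_L-\xi\Psi_\xi\big),\tag{10}$$
where the subscripts denote partial derivatives.

### 5.2. A path to the critical point

**Lemma 5.3.** *Let $0<\psi<\pi$, and let*
$$\Lambda(y)=\sum_{n\in\mathbb Z}\frac{e^{g(y+nL)}}{\cosh(y+nL)-\cos\psi}.$$
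*Denote its even and odd parts by $\Lambda_+$ and $\Lambda_-$. Then $\Lambda_+'<0$ and $\Lambda_->0$ on $(0,L/2)$. Moreover $\Lambda_-'(0)>0>\Lambda_-'(L/2)$.*

*Proof.* We use the product formula
$$\cosh y-\cos\psi=(1-\cos\psi)\prod_{k\in\mathbb Z}\Big(1+\frac{y^2}{(\psi+2\pi k)^2}\Big).$$
Both $\cosh(gy)$ and $\sinh(gy)/(gy)$ are of the form $\prod_{k\ge0}(1+y^2/z_k^2)$. Since $g<1/2$, in both cases $z_k>\psi+2\pi k$.

For $0<z'<z\le\infty$, the function $x\mapsto(1+x/z^2)/(1+x/z'^2)$ is the Laplace transform of a probability measure. Convergent products preserve this property. Hence there are non-zero positive measures $m_\pm$ on $(0,\infty)$ such that
$$\frac{\cosh gy}{\cosh y-\cos\psi}=\int e^{-\tau y^2}m_+(d\tau),\qquad\frac{\sinh gy}{\cosh y-\cos\psi}=\int y\,e^{-\tau y^2}m_-(d\tau).$$
All positive and negative moments of $m_\pm$ are finite, because the left-hand sides are smooth and decay exponentially. We may thus sum and differentiate under the integrals.

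With $\Theta_\tau(y)=\sum_ne^{-\tau(y+nL)^2}$, we obtain
$$\Lambda_+=\int\Theta_\tau\,m_+(d\tau),\qquad\Lambda_-=-\int\frac{\Theta_\tau'}{2\tau}\,m_-(d\tau).$$
By Jacobi's triple product, $\Theta_\tau$ is a function of $\cos(2\pi y/L)$ with positive derivative. So $\Theta_\tau'<0$ on $(0,L/2)$, and $\Theta_\tau''(0)<0<\Theta_\tau''(L/2)$. ∎

**Proposition 5.4.** *The half-line $\{\xi=\chi,\ L>0\}$ lies in $\mathcal G$.*

*Proof.* As $r,s\to0$ when $L\to0$, it suffices to show that all its points are regular. Here $\eta=0$, so (9) gives $\Gamma\ge g$, and the half-line lies in $\mathcal U$.

The function $G$ simplifies to
$$G(W)=\frac{e^{-igW}\sin\chi}{\cos\chi-\cos(W+\chi)}.$$
Write $y=\operatorname{Im}W$. On each circle we then have $f-o=\beta\Lambda(y)$ and $\hat f-\bar o=\bar\beta\Lambda(-y)$ for a constant $\beta\ne0$. The parameter $\psi$ is $\chi$ on $C_1$, and $\pi-\chi$ on $C_2$.

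By Lemmas 4.1(3) and 5.3, each of $u$ and $v$ is a positive multiple of
$$\int_0^L\Lambda(-y)\Lambda'(y)\,dy=-2\int_0^L\Lambda_-\Lambda_+'\,dy>0.$$

Lemma 5.3 also shows that $\Lambda_+'$ and $\Lambda_-'$ have no common zero. Hence $f'$ and $\hat f'$ have no common zero on the two circles. By Lemma 4.1(4), they have no zero in the interior of $\mathcal A$.

Suppose now that $\partial u=\partial v=0$. By Lemma 4.3 we have $\Omega=0$, so that
$$\Xi:=\frac{\partial f}{\zeta f'}=\frac{\partial\hat f}{\zeta\hat f'}$$
is holomorphic near $\mathcal A$. It vanishes at $1$, where $f'$ has a double pole.

On $C_1$, both $\partial f+\frac{\partial r}{2r}\zeta f'$ and $i\zeta f'$ lie in $e^{i\theta/2}\mathbb R$. Thus $\operatorname{Re}\Xi=-\partial r/(2r)$ on $C_1$. Similarly $\operatorname{Re}\Xi=\partial s/(2s)$ on $C_2$. By (R) we get $\Xi=0$, and so $\partial r=\partial s=0$. The Jacobian is therefore non-zero. ∎

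### 5.3. Proof of Theorem 1.2

We work near $\xi=\chi$ and $L=\infty$. The estimates below hold for complex $L$ with bounded imaginary part. By Cauchy's formula, they may be differentiated in $L$.

**The limit $L\to\infty$.** By (9),
$$\Psi=\Psi_0(\xi)+(\xi-\chi)^2e^{-gL}\,\Psi_1-e^{-(1-g)L}\,\Psi_2.\tag{11}$$
Here $\Psi_1$ and $\Psi_2$ are holomorphic in $(\xi,L)$. They tend to $2$ and $2\sin^2\chi/g^2$ respectively as $\xi\to\chi$ and $L\to\infty$. Moreover
$$g\,\Psi_0(\xi)=1+(\xi-\chi)\cot\chi-(1-g)(\xi-\chi)^2+O\big((\xi-\chi)^3\big).$$

Let $u_0(\xi)$ and $v_0(\xi)$ be the limits of (10) as $L\to\infty$. Their values at $\chi$ are $u_c$ and $v_c$. Near $\chi$,
$$u_0'=C(\pi-\xi)\Psi_0''<0,\qquad v_0'=-C\xi\Psi_0''>0.$$
For $\lambda$ near $\lambda_c$, the equation $u_0=\lambda v_0$ thus has an analytic solution $\xi_0(\lambda)$. The difference $\Delta=\xi_0-\chi$ has a simple zero at $\lambda_c$. We put $\rho_0(\lambda)=v_0(\xi_0)$.

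**The curve $u=\lambda v$.** For large $L$, the implicit function theorem gives a unique solution $\xi=\xi(\lambda,L)$ of $u=\lambda v$ near $\chi$. By (10) and (11),
$$\xi-\xi_0=O(Le_L),\qquad\text{where } e_L=|\Delta|e^{-gL}+e^{-(1-g)L}.$$
Let $t(L)$ be the value of $v$ at this solution. By (10),
$$\frac{\lambda\xi_0+\pi-\xi_0}{\pi C}\;t(L)=\big(\Psi-L\Psi_L+(\xi_0-\xi)\Psi_\xi\big)(\xi,L)=(\Psi-L\Psi_L)(\xi_0,L)+O(L^2e_L^2).$$
Using (11), we find constants $K_1,K_2>0$ such that, as $\lambda\to\lambda_c$ and $L\to\infty$,
$$t(L)=\rho_0+L\Big[\big(K_1+o(1)\big)\Delta^2e^{-gL}-\big(K_2+o(1)\big)e^{-(1-g)L}\Big].\tag{12}$$

Fix a large $L_0$, and then take $\lambda$ close enough to $\lambda_c$ that $t'>0$ on $[L_0,L_0+1]$. If $\lambda=\lambda_c$, then $t'>0$ on $[L_0,\infty)$, and we set $L_*=\infty$.

If $\lambda\neq\lambda_c$, then $t'<0$ for large $L$, because $g<1-g$. Differentiating (12) twice shows that $t''<0$ at any zero of $t'$ beyond $L_0$. So there is exactly one such zero $L_*$. As $\lambda\to\lambda_c$, it satisfies
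$$e^{(1-2g)L_*}\sim\frac{(1-g)K_2}{gK_1\Delta^2},\qquad t(L_*)-\rho_0\sim\frac{1-2g}{1-g}\,K_1L_*\Delta^2e^{-gL_*}.\tag{13}$$

The points $(\xi(\lambda,L),L)$ with $L_0<L<L_*$ and $\lambda$ near $\lambda_c$ form a connected set. They are regular, since the Jacobian of $(\xi,L)\mapsto(u-\lambda v,v)$ is $\partial_\xi(u-\lambda v)\cdot t'(L)$.

This set contains $(\chi,L)$ for large $L$. Indeed, the ratio $\lambda=u/v$ at this point has $\Delta=O(Le^{-(1-g)L})$, so that $L<L_*$ by (13). By Proposition 5.4, the whole set lies in $\mathcal G$. Lemma 5.1 then gives $\rho(\lambda)\ge t(L_*)$, where $t(\infty)=v_c$.

**The derivative of $Q$.** Let $\simeq$ denote equality up to an error that is exponentially small in $L$, together with its first derivatives.

We have $N-N'=\sum_{n\ge1}k_\xi(2\pi n/L)$, where for real $y$,
$$k_\xi(y)=\operatorname{Re}\frac{e^{i\varphi-2(\pi-\xi)y}-e^{i\theta-2\xi y}}{1-e^{2\pi(ig-y)}}-\frac{\sinh(\pi-2\xi)y}{\sinh\pi y}.$$
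This function is even, and extends holomorphically, with exponential decay, to a strip around $\mathbb R$. The law of sines gives $k_\xi(0)=2\xi/\pi-2\operatorname{Re}o$. By Poisson summation,
$$N-N'\simeq\frac L{2\pi}\int_0^\infty k_\xi(y)\,dy+\operatorname{Re}o-\frac\xi\pi .$$

Since $A\simeq2\pi\delta\Psi_0(\xi)/(pL)$, formulas (8) give an analytic function $\Phi$ such that
$$p\,\partial_uQ\simeq\Phi(\xi)-\frac\xi\pi A,\qquad p\,\partial_vQ\simeq1-\Phi(\xi)-\frac{\pi-\xi}\pi A.$$
Along our curve $\xi\simeq\xi_0$, and $(\lambda\xi_0+\pi-\xi_0)\rho_0=\pi C\Psi_0(\xi_0)$. Hence, at $t=t(L)$,
$$J(L):=\frac d{dt}Q(\lambda t,t)\simeq J_0(\lambda)-\frac{\delta^2\,\Psi_0(\xi_0)^2}{p^4\rho_0\,L},\tag{14}$$
where $J_0$ does not depend on $L$.

**Conclusion.** If $\lambda=\lambda_c$, then (12) gives $(1-g)L\sim-\log(1-t/v_c)$. By (14), the series is singular at $v_c$, so that $\rho(\lambda_c)=v_c$. Integrating (14), with $\Psi_0(\chi)=1/g$, proves the first statement.

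If $\lambda\ne\lambda_c$, then $J$ is analytic at $L_*$ by (8), and $J'(L_*)>0$ by (14). On the other hand, $t(L)$ has a non-degenerate maximum at $L_*$. So $J$ has a convergent expansion in $\sqrt{t(L_*)-t}$, with a negative coefficient of order one. This proves that $\rho(\lambda)=t(L_*)$, and the second statement follows by integration. The third one follows from (13). ∎

### 5.4. Proof of Theorem 1.3

For $\nu>1$ we have $a=(\nu^2-1)/2$, $b=\nu$ and $c=(\nu^2+1)/2$. Then $a^2+b^2=c^2$, and
$$g=\frac14,\qquad\nu=\cot\frac\theta2,\qquad\chi=2\theta,\qquad p=\nu(\nu+1),\qquad\delta=\frac{\nu(\nu^2-1)}{\nu^2+1}.$$
By Lemma 2.1, $F=2t^{-2}Q(2t,t)$, so that $\lambda=2$.

The function $1-x\cot x$ has positive derivative on $(0,\pi)$. Hence $\lambda_c$ has negative derivative as a function of $\chi$. The equation $\lambda_c=2$ reads $\tan\chi=\pi+\chi$, that is, $\chi=\kappa-\pi$. This gives $\nu_c$, and shows that $\lambda_c-2$ has a simple zero there.

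At this point $1-\chi\cot\chi=\pi/\kappa$. Thus $v_c=2\delta/(\kappa p^2)$ and $2K/v_c^2=6\kappa^2$.

Finally, as $g$ is fixed, the estimates of Section 5.3 are uniform for $\nu$ near $\nu_c$. The function $\rho_0$ is jointly analytic in $(\lambda,\nu)$, and $K'$ is continuous in $\nu$. All statements now follow from Theorem 1.2. ∎

## 6. Final comments and perspectives

**What remains to be proved.** Theorem 1.1 is a complete solution, but our singular analysis is limited in two ways.

First, the exponent $3/2$ is only established near the transition. We expect it to hold for all $\lambda\ne\lambda_c$, so that the transition is unique.

Second, we have worked along the real axis. Theorem 1.3 suggests that
$$[t^n]F(t,\nu_c)\sim\frac{6\kappa^2\,\varrho(\nu_c)^{-n}}{(n\log n)^2},$$
a behaviour of the same form as in [9]. Proving this requires controlling the rest of the circle of convergence.

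**Other weights.** When $w_2>w_1$, the triangle inequality fails, although Theorem 1.1 still applies by Remark 1. On the square lattice, this is the regime where the transition splits in two. It would be interesting to recover this splitting from (1).

**Bijections.** A tree bijection for quartic Eulerian orientations was recently found [1]. The identity $(\partial_u+\partial_v)Q=B(r,s)$ concerns pointed maps, which suggests looking for two-type trees counted by $r$ and $s$.
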